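# The Andreotti–Mayer problem for simple abelian varieties, and a topological characterization of Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a simple principally polarized abelian variety of dimension $g\ge5$ with no vanishing theta-null is a Jacobian if and only if the singular locus of its theta divisor has dimension at least $g-4$. We also characterize non-hyperelliptic Jacobians, among all principally polarized abelian varieties, by the intersection cohomology of the theta divisor.

## 1. Introduction

Let $(A,\Theta)$ be a complex principally polarized abelian variety (ppav) of dimension $g$. Let $N_k\subset\mathcal A_g$ be the locus where $\dim\operatorname{Sing}\Theta\ge k$, and let $\theta_{\rm null}$ be the locus where an even theta constant vanishes. Andreotti and Mayer [AM] proved that the closure $\overline{\mathcal J}_g$ of the Jacobian locus is an irreducible component of $N_{g-4}$. There are other components. The following conjecture, which goes back to work of Beauville [B] and Debarre [D], says where they lie.

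**Conjecture.** $N_{g-4}\subset\overline{\mathcal J}_g\cup\theta_{\rm null}$.

### Previous results

- The conjecture holds for $g=4,5$, by the theory of Prym varieties [B], [D]. Debarre [D] constructed extra components of $N_{g-4}$ for every $g\ge5$, all inside $\theta_{\rm null}$.
- Motivated by the conjecture, Grushevsky and Salvati Manni [GSM1] characterized Jacobians inside $\theta_{\rm null}$ for $g=4$. Analogues up to extra components hold in higher genus [AC], [GSM2].
- Ciliberto and van der Geer [CG] bounded the codimensions of the loci $N_k$.
- Ein and Lazarsfeld [EL] proved that $N_{g-2}$ is the locus of products.
- Meng–Popa [MP] and Huang–Jiang [HJ], using [Ch], recently proved that $\dim\operatorname{Sing}\Theta=g-3$ characterizes hyperelliptic Jacobians.

To my knowledge, the conjecture was open for every $g\ge6$, even when $\operatorname{End}(A)=\mathbb Z$.

### New results

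Consider the following topological condition.

> **(F)** For all but finitely many characters $\rho:\pi_1(A)\to U(1)$, we have $IH^j(\Theta,\mathbb C_\rho)=0$ for all $j\ne g-1$.

It holds for every simple ppav and for every Jacobian (Lemma 2.1).

**Theorem A.** *Let $(A,\Theta)$ be a ppav of dimension $g\ge5$ with no vanishing theta-null. Then $(A,\Theta)$ is the Jacobian of a smooth curve if and only if $\dim\operatorname{Sing}\Theta\ge g-4$ and (F) holds. In particular, the conjecture holds for all simple abelian varieties.*

The non-simple ppavs form a countable union of closed subsets of $\mathcal A_g$. Hence every component of $N_{g-4}$ other than $\overline{\mathcal J}_g$ lies in $\theta_{\rm null}$ or consists entirely of non-simple ppavs.

The second theorem also applies inside $\theta_{\rm null}$.

**Theorem B.** *For an indecomposable ppav of dimension $g\ge5$, the following are equivalent.*

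1. *$(A,\Theta)$ is the Jacobian of a non-hyperelliptic curve.*
2. *(F) holds and $\Theta$ is not $\mathbb Q$-factorial.*
3. *(F) holds and $\dim IH^2(\Theta)>\binom{2g}{2}$.*

*In particular, a simple ppav is a non-hyperelliptic Jacobian if and only if $\Theta$ is not $\mathbb Q$-factorial.*

Intersection cohomology is a topological invariant [GM], and $IH^0$ detects irreducibility. So Theorem B gives:

**Corollary C.** *Let $g\ge5$. If the pair $(A,\Theta)$ is homeomorphic to $(JC,\Theta_C)$ for a non-hyperelliptic curve $C$, then $(A,\Theta)$ is a Jacobian.*

I do not prove the conjecture for non-simple ppavs that fail (F).

### Method

Hodge theory provides a subscheme $Z\subset\operatorname{Sing}\Theta$ such that $I_Z(2\Theta)$ has higher cohomology for only finitely many twists by $\operatorname{Pic}^0(A)$. The main step is a structure theorem for all such subschemes (Theorem 3.1). It leaves three cases. In two of them, a fixed point calculation produces a vanishing theta-null (§5). In the third, we find a surface in the base locus of $\Gamma_{00}$ (§4), and apply the following recent result.

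**Theorem 1.1** (Grushevsky–Shatsila [GS, Theorem 1]). *Let $(A,\Theta)$ be indecomposable of dimension $g\ge4$. Let $\Gamma_{00}\subset H^0(A,2\Theta)$ be the space of sections vanishing to order at least $4$ at the origin. If the base locus of $\Gamma_{00}$ has positive dimension, then $(A,\Theta)$ is the Jacobian of a smooth curve.*

The use of Hodge ideals for theta divisors comes from [MuP]. Theta-duality and the associated Chern character computation come from [PP]. Lemma 3.2 adapts the symmetry argument of Meng–Popa [MP], who, like [HJ], treat ideals for which there is no higher cohomology at all. For non-hyperelliptic Jacobians the higher cohomology is nonzero, and it is what produces the surface.

### Notation

Let $\Theta$ be the divisor of Riemann's theta function $\theta$, and put
$$L=\mathcal O_A(\Theta),\qquad L_b=t_b^*L,\qquad \theta_b(x)=\theta(x+b),\qquad P_b=L_b\otimes L^{-1}.$$
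We often write tensor products with vector bundles by juxtaposition. The derived dual of $F$ is $F^\vee$.

Let $\Phi$ be the Fourier–Mukai autoequivalence of $D^b(A)$ [Mu]. The derived fibre of $\Phi F$ at $b$ is $R\Gamma(A,FP_b)$. Write $F*G=Rm_*(F\boxtimes G)$, where $m$ is addition. Then
$$\Phi L=L^{-1},\qquad \Phi\mathbb C_a=P_a,\qquad \Phi(F*G)=\Phi F\otimes\Phi G.$$
The functor $\Phi$ identifies sheaves of finite length with *homogeneous* bundles, that is, iterated extensions of the $P_a$. A direct summand of a homogeneous bundle is therefore homogeneous.

## 2. The input from Hodge theory

**Lemma 2.1.** *Condition (F) holds if $A$ is simple or if $(A,\Theta)$ is a Jacobian.*

*Proof.* By generic vanishing for perverse sheaves [KW], [Sc], the exceptional characters lie in finitely many translates of the character groups of quotients $A/B$, with $B$ a nonzero abelian subvariety. If $A$ is simple, this set is finite.

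For the Jacobian of $C$, the space $IH^*(\Theta,\mathbb C_\rho)$ is a summand of $H^*(C^{(g-1)},\mathbb C_\rho)\subset H^*(C,\mathbb C_\rho)^{\otimes(g-1)}$. For $\rho\ne1$ this is concentrated in degree $g-1$. ∎

An irreducible theta divisor is normal with rational singularities [EL]. In particular its singular locus has dimension at most $g-3$.

**Proposition 2.2.** *Let $\Theta$ be irreducible and $g\ge5$. There is an ideal $I\subset\mathcal O_A$, with zero scheme $Z$, such that:*

(a) *$Z=-Z$, and locally $I$ contains $\theta$ and all $\partial_i\theta$;*

(b) *$Z$ contains every component of $\operatorname{Sing}\Theta$ of dimension at least $g-4$;*

(c) *if (F) holds, then for all but finitely many $P\in\operatorname{Pic}^0(A)$ we have $H^i(IL^2P)=0$ for all $i>0$;*

(d) *if $\dim IH^2(\Theta)>\binom{2g}2$, then $H^{g-3}(IL^2)\ne0$.*

*Proof.* Consider the mixed Hodge module $M=W_{g+1}\mathcal O_A(*\Theta)$ [Sa]. Its quotient $M/\mathcal O_A$ is the intersection cohomology module of $\Theta$, up to a Tate twist. Olano's weighted Hodge ideals are defined by $F_pM=I_p^{W_1}(\Theta)\,L^{p+1}$. The ideal $I_p^{W_1}(\Theta)$ is trivial exactly where the minimal exponent $\tilde\alpha$ of $\Theta$ exceeds $p+1$ [O]. Rational singularities have $\tilde\alpha>1$, so $F_0M=L$. Put $I=I_1^{W_1}(\Theta)$.

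(a) Symmetry holds because the filtrations are canonical. The rest follows from $F_1\mathcal D_A\cdot F_0M\subset F_1M$.

(b) Along a component of $\operatorname{Sing}\Theta$ of codimension $c$ in $A$, one has $\tilde\alpha\le c/2$ [SY, §1.1].

(c) The first two nonzero graded pieces of the de Rham complex of $M/\mathcal O_A$ are
$$\mathcal O_\Theta(\Theta)\qquad\text{and}\qquad\big[\,\mathcal O_\Theta(\Theta)^{\oplus g}\to IL^2/L\,\big],$$
the latter in degrees $-1,0$. Let $P$ correspond to the unitary character $\rho$. After tensoring with $P$, the $i$-th hypercohomology groups of these pieces are the Hodge summands $IH^{g-1,i}$ and $IH^{g-2,i+1}$ of $IH^{g-1+i}(\Theta,\mathbb C_\rho)$. This is Saito's strictness theorem; see [PPS] for unitary twists.

For $i\ge1$ we have $H^i(LP)=0$ and $H^i(\mathcal O_\Theta(\Theta)P)=H^{i+1}(A,P)$. We obtain exact sequences
$$H^{i+1}(A,P)^{\oplus g}\to H^i(IL^2P)\to IH^{g-2,i+1}(\Theta,\mathbb C_\rho)\to H^{i+2}(A,P)^{\oplus g}.$$
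The outer terms vanish for $P\ne\mathcal O_A$, which proves (c).

(d) Suppose $H^{g-3}(IL^2)=0$. The sequence with $P=\mathcal O_A$ gives $\dim IH^{g-2,g-2}\le g^2$. Also $IH^{g-1,g-3}\cong H^{g-2}(\mathcal O_A)$ has dimension $\binom g2$. By Hodge symmetry and Poincaré duality,
$$\dim IH^2(\Theta)=\dim IH^{2g-4}(\Theta)\le g^2+2\tbinom g2=\tbinom{2g}2.\qquad∎$$

## 3. The structure theorem

In §§3–5, $\Theta$ is irreducible and $Z\subset\Theta$ is a closed subscheme of dimension $k$, with $1\le k\le g-3$. It need not be reduced or equidimensional. We write $I\subset\mathcal O_A$ for its ideal and **assume that**
$$\Sigma=\{a\in A: H^i(ILL_{-a})\ne0\text{ for some }i>0\}$$
**is finite.**

Put
$$K=\Phi(IL),\qquad E=\Phi(\mathcal O_ZL),\qquad T=(IL)*L.$$
There is a triangle $K\to L^{-1}\xrightarrow{\rm res}E$. Locally, $E$ is a complex of free modules in degrees $0,\dots,k$, and $K$ is one in degrees $0,\dots,k+1$.

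Thus $\mathcal H^0(K^\vee)$ is a quotient $\mathcal O_VL$ of $L$. The subscheme $V$ is the *theta-dual* of $Z$. Its points are the $b$ such that $\theta_b$ vanishes on the scheme $Z$. So $0\in V$ and $Z+V\subset\Theta$. Put $U=A\setminus V$.

We have $\operatorname{codim}V\ge2$. Otherwise a component $V_0$ of $V$ would satisfy $V_0+y=\Theta$ for all $y\in Z$, and $\Theta$ would have a nontrivial stabilizer.

The derived fibre of $T$ at $a$ is $R\Gamma(ILL_{-a})$. Hence the sheaves $\mathcal H^iT$ for $i>0$ have finite length and are supported in $\Sigma$. Since $\Phi T=KL^{-1}$,
$$\mathbb H^{-j}(K^\vee LP_a)=\operatorname{Hom}(K,LP_a[-j])=\operatorname{Hom}(T,\mathbb C_a[-j])=H^j(ILL_{-a})^*.\tag{1}$$

In particular, a morphism $K\to LP_a[-k-1]$ corresponds to a functional $\lambda$ on $H^{k+1}(ILL_{-a})=H^k(\mathcal O_ZLL_{-a})$. On the top cohomology of the fibre at $b$, this morphism is
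$$H^k(\mathcal O_ZL_b)\to\mathbb C,\qquad s\mapsto\lambda(s\,\theta_{-a-b}),\tag{2}$$
up to a nonzero scalar. Indeed, by the Künneth formula it restricts $s\boxtimes\theta_b$ to $m^{-1}(a)$ and then applies $\lambda$, and $\theta_b(a-x)=\theta_{-a-b}(x)$.

**Theorem 3.1.** *One of the following holds.*

**(i)** *$K|_U=0$.*

**(ii)** *There are a point $\sigma\in A$ and a morphism $u:K\to LP_\sigma[-k-1]$ that is an isomorphism over $U$. Its dual fits in a triangle*
$$L^{-1}P_{-\sigma}[k+1]\xrightarrow{u^\vee}K^\vee\to\mathcal O_VL.\tag{3}$$
*Moreover $\dim V=g-k-2$, $V=-\sigma-V$ as sets, and*
$$\operatorname{ch}(\mathcal O_VL)=\sum_{j\ge k+2}\big(1+(-1)^{j-k}\big)\frac{[\Theta]^j}{j!}.\tag{4}$$

The proof starts from the following lemma.

**Lemma 3.2.** *The morphism $e:T\to(IL)*(\mathcal O_ZL)$ induced by $L\to\mathcal O_ZL$ factors through $\tau_{\ge1}T$.*

*Proof.* Exchanging the factors of $A\times A$ acts on the vector bundle $L*L$. On the fibre $H^0(LL_{-a})$ it acts by a lift of $x\mapsto a-x$. This action is scalar, because all second order theta functions are even. It fixes $\theta(x)\theta(a-x)$, so it is trivial.

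A local section of $\mathcal H^0T$ is a local section of $m_*(L\boxtimes L)$ that vanishes on $Z\times A$. By symmetry it vanishes on $A\times Z$. So it maps to zero in $m_*(IL\boxtimes\mathcal O_ZL)\subset m_*(L\boxtimes\mathcal O_ZL)$. The target of $e$ has no negative cohomology, so $e$ restricts to zero on $\mathcal H^0T$. ∎

*Proof of Theorem 3.1.* Applying $\Phi$ to Lemma 3.2 gives a factorization
$$1\otimes{\rm res}:\ KL^{-1}\to\Phi(\tau_{\ge1}T)\to K\otimes E.\tag{5}$$
The cohomology sheaves of the middle term are the homogeneous bundles $\Phi(\mathcal H^iT)$, $i\ge1$.

**Step 1: the sheaves $\mathcal H^iK$ are locally free on $U$.** Near a point of $U$, the morphism res is given by a nowhere vanishing section of the degree $0$ term of $E$. It therefore has a local left inverse. By (5), each $\mathcal H^i(K)L^{-1}$ is locally on $U$ a direct summand of a vector bundle.

**Step 2: $\mathcal H^iK|_U=0$ for $i\le k$.** The closed points of $Z$ where $\mathcal O_Z$ has depth less than $k$ lie in a closed subset $Z'$ of dimension less than $k$. Choose $y\in Z$ outside $\Sigma-Z'$.

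The sheaf $(IL)*\mathbb C_y$ is the translate of $IL$ by $y$, so it has depth at least $k+1$ at every point of $\Sigma$. Hence
$$\operatorname{Ext}^i\big(\mathcal H^iT,(IL)*\mathbb C_y\big)=0\qquad(1\le i\le k).$$
Compose $e$ with evaluation at $y$ to get $e_y:T\to(IL)*\mathbb C_y$. By Lemma 3.2 and this vanishing, $e_y$ restricts to zero on $\tau_{\le k}T$.

Since $\Phi$ preserves $D^{\ge k+1}$, it follows that $\Phi(e_y)$ is zero on $\mathcal H^i$ for $i\le k$. But this map is multiplication by $\theta_y$, from $\mathcal H^i(K)L^{-1}$ to $\mathcal H^i(K)P_y$. So $\mathcal H^iK$ is a torsion sheaf, and it vanishes on $U$ by Step 1.

**Step 3: the remaining sheaf.** Now $K|_U=\mathcal G[-k-1]$ for a vector bundle $\mathcal G$ on $U$. If $\mathcal G=0$, we are in case (i). Assume that its rank $r$ is positive.

Since $k\ge1$, Step 2 shows that $L^{-1}\to\mathcal H^0E$ is an isomorphism on $U$. Thus the composite (5) induces an isomorphism on $\mathcal H^{k+1}$ over $U$. So $\mathcal GL^{-1}$ is a global direct summand of $\Phi(\mathcal H^{k+1}T)|_U$.

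The corresponding idempotent extends across $V$, because $\operatorname{codim}V\ge2$. Hence $\mathcal G\cong(L\mathcal N)|_U$ for a homogeneous bundle $\mathcal N$ of rank $r$. By Hartogs' theorem this isomorphism extends to a map $\mathcal H^{k+1}K\to L\mathcal N$. We obtain a triangle
$$R\to K\xrightarrow{u}L\mathcal N[-k-1].$$
The complex $R$ is supported on $V$ and lies in $D^{\le k+2}$. Put
$$Q=\mathcal H^{k+2}R=\operatorname{coker}(\mathcal H^{k+1}K\to L\mathcal N).$$
The dual triangle is
$$L^{-1}\mathcal N^\vee[k+1]\to K^\vee\to R^\vee.\tag{6}$$
It shows that $R^\vee\in D^{\le0}$ and $\mathcal H^0(R^\vee)=\mathcal O_VL$.

**Step 4: a quotient of $Q$.** Choose a surjection $\mathcal N\to P_\sigma$. By (2), the resulting map $\mathcal H^{k+1}K\to LP_\sigma$ vanishes on the fibre at each point of $-\sigma-V$. So $Q$ surjects onto the restriction of $LP_\sigma$ to $-\sigma-V_{\rm red}$. Since $Q$ is supported on $V$, we get $-\sigma-V\subset V$. This is an equality of sets, because $x\mapsto-\sigma-x$ is an involution.

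**Step 5: $R^\vee$ is a sheaf.** Let $c=\operatorname{codim}V$, and let $V_0$ be a reduced component of codimension $c$. We have $\mathcal Ext^p(\mathcal H^qR,\mathcal O_A)=0$ unless $p\ge c$ and $q\le k+2$. Therefore $R^\vee\in D^{\ge c-k-2}$, and Step 4 gives
$$\mathcal H^{c-k-2}(R^\vee)=\mathcal Ext^c(Q,\mathcal O_A)\supset\omega_{V_0}L^{-1}P_{-\sigma},$$
where $\omega_{V_0}$ is the dualizing sheaf. In particular $c\le k+2$, and
$$H^0(\omega_{V_0}P_{a-\sigma})\subset\mathbb H^{c-k-2}(R^\vee LP_a)\qquad\text{for all }a\in A.\tag{7}$$

The left side of (7) is nonzero for infinitely many $a$. To see this, let $B\ne A$ be the connected stabilizer of $V_0$, and let $Y$ be a resolution of $V_0/B\subset A/B$. By Ueno's theorem $Y$ is a point or of general type. It is birational to a subvariety of an abelian variety, so $\chi(\omega_Y)>0$ [EL, Theorem 3]. Generic vanishing and semicontinuity give $H^0(\omega_YP)\ne0$ for every $P\in\operatorname{Pic}^0(A/B)$. These sections pull back to sections of $\omega_{V_0}P$, because $V_0\to V_0/B$ is smooth with trivial relative canonical bundle.

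If $c<k+2$, then (1) and (6) show that the right side of (7) vanishes for all but finitely many $a$. This is a contradiction. Hence $c=k+2$ and $R^\vee=\mathcal O_VL$.

**Step 6: $r=1$.** By Grothendieck–Riemann–Roch, $\operatorname{ch}_j(E)$ is the cohomological Fourier transform of $\operatorname{ch}_{g-j}(\mathcal O_ZL)$. So it vanishes for $j>k$. For these $j$ we get $\operatorname{ch}_j(K^\vee)=[\Theta]^j/j!$, and (6) gives
$$\operatorname{ch}_j(\mathcal O_VL)=\big(1+(-1)^{j-k}r\big)\frac{[\Theta]^j}{j!}.$$
The left side vanishes for $j=k+1$, since $c=k+2$. Hence $r=1$ and $\mathcal N=P_\sigma$. Now (3) and (4) follow. ∎

## 4. The case σ = 0 gives a Jacobian

**Proposition 4.1.** *Suppose that $k\ge g-4$, that $I$ contains all $\partial_i\theta$, and that case (ii) holds with $\sigma=0$. Then $(A,\Theta)$ is the Jacobian of a smooth curve.*

*Proof.* Tensor (3) with $L$ and take cohomology. By (1) we get an exact sequence
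$$H^{k+1}(\mathcal O_A)\xrightarrow{\alpha}H^0(IL^2)^*\to H^0(\mathcal O_VL^2)\to H^{k+2}(\mathcal O_A)\to0,$$
and isomorphisms $H^j(\mathcal O_VL^2)\cong H^{k+2+j}(\mathcal O_A)$ for $j\ge1$. Let $\Pi\subset H^0(IL^2)$ be the annihilator of the image of $\alpha$. Then
$$\chi(\mathcal O_VL^2)=\dim\Pi+\sum_{j\ge k+2}(-1)^{j-k}\binom gj.$$
On the other hand, (4) and Riemann–Roch give $\chi(\mathcal O_VL^2)=\sum_{j\ge k+2}(1+(-1)^{j-k})\binom gj$. Hence
$$\dim\Pi=\sum_{j\ge k+2}\binom gj.\tag{8}$$

*Claim. If $\phi\in H^0(L^2)$ and all its first derivatives lie in $I$, then $\phi\in\Pi$.*

Under (1), $u$ is a morphism $T\to\mathbb C_0[-k-1]$. The map $\alpha$ composes it with elements of $H^{k+1}(\mathcal O_A)=\operatorname{Ext}^{k+1}(\mathbb C_0,\mathbb C_0)$. The algebra $\operatorname{Ext}^*(\mathbb C_0,\mathbb C_0)$ is generated by its degree one part, the tangent space of $A$ at $0$. So the image of $\alpha$ is spanned by composites of the form
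$$T\xrightarrow{\mu}\mathbb C_0[-1]\xrightarrow{v}\mathbb C_0,$$
with $v$ a tangent vector.

Represent $T$ near $0$ by a minimal free complex $T^0\xrightarrow{d}T^1\to\cdots$. The composite above is the functional $\pm\mu\circ\partial_vd$ on $T^0\otimes\mathbb C_0=H^0(IL^2)$. It kills every section that extends to a section of $ILL_{-\varepsilon v}$ over $\mathbb C[\varepsilon]/(\varepsilon^2)$. By the theorem of the square, $LL_{-\varepsilon v}\cong t_{-\varepsilon v/2}^*L^2$. So $\phi-\frac\varepsilon2\partial_v\phi$ is such an extension of $\phi$. This proves the claim.

The claim applies to the sections
$$\theta^2,\qquad \phi_{ij}=\theta\,\partial_i\partial_j\theta-\partial_i\theta\,\partial_j\theta\quad(i\le j).$$
They are linearly independent, as one sees by restricting to $\Theta$, whose Gauss map is dominant. Their number is $1+g+\binom g2$.

For $k=g-3$, formula (8) gives $\dim\Pi=g+1$, which is too small. So $k=g-4$, and (8) gives exactly $\dim\Pi=1+g+\binom g2$. Hence $\theta^2$ and the $\phi_{ij}$ form a basis of $\Pi$.

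Now let $b\in V$. Since $V=-V$, both $\theta_b$ and $\theta_{-b}$ lie in $I$. The claim applies to their product, so
$$\theta_b\theta_{-b}\in\langle\theta^2,\phi_{ij}\rangle.$$
Let $\kappa$ be the vector of second order theta functions. By Riemann's formula $\theta(x+b)\theta(x-b)=\kappa(x)\cdot\kappa(b)$, this says that
$$\kappa(b)\in\langle\kappa(0),\partial_i\partial_j\kappa(0)\rangle.$$
So $b$ is a base point of $\Gamma_{00}$. Since $\dim V=g-k-2=2$, Theorem 1.1 applies. ∎

## 5. The other cases give a vanishing theta-null

**Proposition 5.1.** *Suppose that $g\ge5$, $Z=-Z$ and $Z\subset\operatorname{Sing}\Theta$. In case (i), and in case (ii) with $\sigma\ne0$, some even theta constant vanishes.*

In case (ii), the symmetry of $Z$ gives $P_\sigma\cong P_{-\sigma}$ on $U$, hence on $A$. So $\sigma\in A[2]$ and $V+\sigma=V$ as sets. In case (i), we put $\sigma=0$ for the rest of this section. Let $h\in\{1,2\}$ be the order of $\sigma$.

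For $x\in A[2]$ let $\epsilon(x)=(-1)^{\operatorname{mult}_x\Theta}$ be its parity. With $\langle\ ,\ \rangle$ the Weil pairing, we have
$$\epsilon(x+y)=\epsilon(x)\epsilon(y)\langle x,y\rangle,\qquad\sum_{x\in A[2]}\epsilon(x)=2^g.$$
Define
$$\psi(x)=\langle\sigma,x\rangle,\qquad\psi'(x)=\epsilon(x)\epsilon(x+\sigma)=\epsilon(\sigma)\psi(x).$$
Then $H=\{\psi=1\}$ has index $h$ in $A[2]$, and $H'=\{\psi'=1\}$ is a coset of $H$. Let $S$ be the set of odd points of $H'$. Outside $H'$ the values of $\epsilon$ cancel in pairs, so $\sum_{H'}\epsilon=2^g$. Hence $H'$ contains even points, and
$$|S|=\frac{2^g(2^g-h)}{2h}.\tag{9}$$
Finally, put $X=Z\cap A[2]$ and $W=V\cap A[2]$, as sets.

**Lemma 5.2.** *$X$ does not contain $S$, and $W$ contains no translate of $S$.*

*Proof.* By Riemann's addition formula, the functions $\theta[o](p+q)\,\theta[o](p-q)$, for odd characteristics $o$, form a basis of $\bigwedge^2H^0(L^2)$.

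If $h=1$, all odd $o$ lie in $S$. In this case put $G_+=H^0(L^2)$ and $G_-=0$.

If $h=2$, lift translation by $\sigma$ to an involution of $L^2$. Let $G_\pm\subset H^0(L^2)$ be its eigenspaces, each of dimension $2^{g-1}$. The involution multiplies the basis element indexed by $o$ by $\langle\sigma,o\rangle$, up to a sign independent of $o$. So the elements with $o\in S$ span one of its two eigenspaces in $\bigwedge^2H^0(L^2)$. By (9), this eigenspace is $\bigwedge^2G_+\oplus\bigwedge^2G_-$.

In both cases, for $f_1,f_2$ in the same space $G_\pm$ we can therefore write
$$f_1(p)f_2(q)-f_2(p)f_1(q)=\sum_{o\in S}c_o\,\theta[o](p+q)\,\theta[o](p-q).\tag{10}$$

Suppose $S\subset X$. Then $S\subset\operatorname{Sing}\Theta$, so (10) vanishes to second order along $p=q$. This makes all the ratios $f_1/f_2$ constant, which is absurd.

Suppose $x+S\subset W$ for some $x$. Then every $\theta[o]$ with $o\in S$ vanishes on $Z+x$. By (10), all the ratios $f_1/f_2$ are invariant under translation by the points of $Z+x$. As $\dim Z\ge1$, they are invariant under a nonzero abelian subvariety $B$. The map defined by $|2\Theta|$ then sends a general coset of $B$ into a line. This is impossible, since that map embeds $A/\pm1$. ∎

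*Proof of Proposition 5.1.* Assume that no even theta constant vanishes, so that all points of $\Theta\cap A[2]$ are odd. We have $X+W\subset\Theta$, $0\in W$ and $W+\sigma=W$. It follows that
$$X\subset X+W\subset S.\tag{11}$$

**The fixed point formula.** Let $\iota=-1_A$. For $x\in A[2]$ put
$$z(x)=\sum_i(-1)^i\operatorname{tr}\big(\iota\mid\operatorname{Tor}_i^{\mathcal O_A}(\mathcal O_Z,\mathbb C_x)\big).$$
This is an integer, and it vanishes for $x\notin X$. For a function $f$ on $A[2]$, define
$$\hat f(\eta)=2^{-g}\sum_{x\in A[2]}\epsilon(x+\eta)f(x).$$
By orthogonality of characters, this transform is an involution. It preserves the sum of the values of a function, and $\hat1=1$, $\hat\psi=\psi'$.

For $\eta\in A[2]$, let $\iota$ act on $L_\eta$ so as to fix $\theta_\eta$. It then acts on the fibre at $x\in A[2]$ by $\epsilon(x+\eta)$. The holomorphic Lefschetz formula on $A$, applied to the sheaf $\mathcal O_ZL_\eta$, gives
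$$\hat z(\eta)=\sum_i(-1)^i\operatorname{tr}\big(\iota\mid H^i(\mathcal O_ZL_\eta)\big)\in\mathbb Z.$$

**The values off $W$.** Let $\eta\notin W$. By Theorem 3.1, $H^0(\mathcal O_ZL_\eta)$ is spanned by $\theta_\eta$. In case (i) there is no other cohomology. In case (ii) there is also a one-dimensional $H^k$, on which we now compute the trace.

By (1), the dual of $H^k(\mathcal O_ZLL_\sigma)$ is $\operatorname{Hom}(\mathcal H^{k+1}K,LP_\sigma)$, which is one-dimensional. So $\iota$ acts on it by a sign $s$. By (2), multiplication by $\theta_{\sigma+\eta}$ maps $H^k(\mathcal O_ZL_\eta)$ isomorphically onto $H^k(\mathcal O_ZL_\eta L_{\sigma+\eta})$. The actions of $\iota$ on the isomorphic bundles $L_\eta L_{\sigma+\eta}$ and $LL_\sigma$ differ by $\epsilon(\eta)\epsilon(\sigma+\eta)\epsilon(\sigma)=\psi(\eta)$, as one sees at the origin.

Putting $s=0$ in case (i), we have in both cases
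$$\hat z=1+s\psi\qquad\text{off }W.$$
The function $1+s\psi$ equals $h$ on a coset of $H$, and this coset contains a translate of $S$. By Lemma 5.2 there is a point $\eta_0\notin W$ with $\hat z(\eta_0)=h$. In particular $X\ne\emptyset$, and then (11) gives $W\subset H$.

**The values on $W$ and $X$.** By (11), $\hat z$ takes the constant value $-2^{-g}\sum z$ on $W$. Therefore
$$\hat z=1+s\psi-v\,\mathbf 1_W,\qquad v=1+s+2^{-g}\textstyle\sum z\in\mathbb Z.\tag{12}$$
Transforming back,
$$z=1+s\psi'-v\,\widehat{\mathbf 1_W}.\tag{13}$$
If $h=2$, evaluate (13) at a point outside $H'$. There $z=0$. Also $\widehat{\mathbf 1_W}=0$ there, because the terms for $\eta$ and $\eta+\sigma$ cancel. Hence $s=1$. So $1+s=h$ in both cases.

By (11) and (13), $z$ takes a constant value $w\in\mathbb Z$ on $X$. Equations (12) and (13) now give
$$w=h+2^{-g}v|W|,\qquad v=h+2^{-g}w|X|.\tag{14}$$
Summing (12) over $A[2]$ gives $w|X|+v|W|=2^{2g}$. Consequently
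$$v+w=2h+2^g.$$

**The contradiction.** The equality $\hat z(\eta_0)=h$ shows that $w$ divides $2^gh$. Evaluating (13) at an even point of $H'$ shows that $v$ divides $2^gh$. So $v$ and $w$ are powers of $2$ up to sign. For $g\ge5$, the number $2h+2^g$ is not a difference of two powers of $2$. Hence $\{v,w\}=\{2h,2^g\}$.

If $v=2^g$, then (9) and (14) give $|X|=|S|$, so $X=S$ by (11). If $w=2^g$, they give $|W|=|S|$, so $x+W=S$ for any $x\in X$. Both conclusions contradict Lemma 5.2. ∎

## 6. Proofs of the main theorems

*Proof of Theorem A.* A Jacobian satisfies $\dim\operatorname{Sing}\Theta\ge g-4$ by [AM], and satisfies (F) by Lemma 2.1.

Conversely, assume these two conditions. Products have vanishing theta-nulls, so $\Theta$ is irreducible. The scheme $Z$ of Proposition 2.2 has dimension $k\in\{g-4,g-3\}$ and satisfies the assumptions of §3. Since no theta-null vanishes, Proposition 5.1 leaves only case (ii) of Theorem 3.1 with $\sigma=0$. By Proposition 4.1, $(A,\Theta)$ is a Jacobian.

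The last assertion of the theorem follows from Lemma 2.1. ∎

*Proof of Theorem B.* First consider the Jacobian of a curve $C$, with the resolution $C^{(g-1)}\to\Theta$. We have $b_2(C^{(g-1)})=\binom{2g}2+1$, and $\operatorname{Pic}(C^{(g-1)})/\operatorname{Pic}(A)$ has rank one.

If $C$ is not hyperelliptic, the resolution is small, by Martens' theorem, and is not an isomorphism. Then $\Theta$ is not $\mathbb Q$-factorial and $\dim IH^2(\Theta)=\binom{2g}2+1$. With Lemma 2.1, this shows that condition 1 implies conditions 2 and 3.

If $C$ is hyperelliptic, the resolution contracts a divisor, which accounts for the extra class. Then conditions 2 and 3 both fail. By [MP, Theorem G] or [HJ], every ppav with $\dim\operatorname{Sing}\Theta=g-3$ is a hyperelliptic Jacobian. We may therefore assume from now on that $\dim\operatorname{Sing}\Theta\le g-4$.

*2 ⇒ 3.* The singular locus has codimension at least $3$ in $\Theta$, so $IH^2(\Theta,\mathbb Q)=H^2(\Theta_{\rm reg},\mathbb Q)$. The space $H^2(A,\mathbb Q)$ injects into it, as one sees by restricting to a general complete intersection surface in $\Theta_{\rm reg}$.

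Suppose the two spaces are equal, and let $D$ be a Weil divisor on $\Theta$. Its class on $\Theta_{\rm reg}$ comes from a rational Hodge class on $A$, hence from a $\mathbb Q$-divisor on $A$. So on a resolution $\widetilde\Theta$, a multiple of the strict transform of $D$ is linearly equivalent to the sum of a divisor from $A$, an exceptional divisor, and an element of $\operatorname{Pic}^0(\widetilde\Theta)$. The last also comes from $A$, since rationality of the singularities gives $H^1(\mathcal O_{\widetilde\Theta})=H^1(\mathcal O_\Theta)=H^1(\mathcal O_A)$. Thus every $D$ is $\mathbb Q$-Cartier, contrary to condition 2.

*3 ⇒ 1.* Take $Z$ as in Proposition 2.2. By part (d), $H^{g-4}(\mathcal O_ZL^2)\ne0$. Hence $k=\dim Z=g-4$, and §3 applies.

By (1), a nonzero functional $\lambda$ on $H^k(\mathcal O_ZL^2)$ defines a morphism $K\to L[-k-1]$. By (2), on the fibre at $b$ it is $s\mapsto\lambda(s\,\theta_{-b})$. For general $b$, the cokernel of $\theta_{-b}:\mathcal O_ZL_b\to\mathcal O_ZL^2$ has support of dimension less than $k$, so this multiplication is surjective on $H^k$. The morphism is therefore nonzero at a general point.

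This excludes case (i) of Theorem 3.1. In case (ii) it gives a nonzero map $LP_\sigma\to L$ on $U$. That map extends to $A$, so $\sigma=0$. By Proposition 4.1, $(A,\Theta)$ is a Jacobian. It is not hyperelliptic, because $\dim\operatorname{Sing}\Theta=g-4$. ∎
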